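# The UNil groups of all virtually cyclic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute Cappell's UNil groups, with decoration $\langle-\infty\rangle$, for every virtually cyclic group and every orientation character. The even groups have explicit bases indexed by conjugacy classes. Each odd group is $0$, $(\mathbb Z/2)^\infty$ or $(\mathbb Z/2)^\infty\oplus(\mathbb Z/4)^\infty$, and a finite group-theoretic criterion decides which.

## 1. Results

The Farrell–Jones conjecture reduces the $L$-theory of group rings to that of virtually cyclic groups. Finite groups and groups mapping onto $\mathbb Z$ are classical. The remaining ones are the amalgams $V=V_1*_FV_2$, where $F$ is finite and has index two in each $V_i$. For an orientation character $w:V\to\{\pm1\}$, Cappell [Ca] splits the surgery obstruction group of $V$ into a Mayer–Vietoris term and
$$U_n(V,w)=\mathrm{UNil}^{\langle-\infty\rangle}_n(\mathbb ZF;\mathbb Z[V_1-F],\mathbb Z[V_2-F]).$$

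**Previous results.** Farrell [Fa] bounded the exponent of UNil. The case $F=1$ was settled by Connolly–Koźniewski [CK], Connolly–Ranicki [CR], Connolly–Davis [CD] and Banagl–Ranicki [BR]. Khan [K1, K2] studied $V=F\times D_\infty$ with $w=1$ when $F$ has a normal abelian Sylow 2-subgroup. He reduced the problem to that subgroup, computed $U_0,U_1,U_2$ when it has exponent two, and computed all four groups for $F=C_2$. Wolters [Wo] detected the subgroup of $L_0(\mathbb F_2V)$ generated by pairs of involutions. I know of no complete calculation beyond these.

We determine the abelian group $U_n(V,w)$ for all $V$, $w$ and $n$. We do not treat the decorations $h,s$, or the Verschiebung action available when $V=F\times D_\infty$.

Let $\phi:V\to\{\pm1\}$ be the character that is $-1$ on each $V_i-F$. Put $V_+=\ker\phi$, with degree map $\deg:V_+\to V_+/F=\mathbb Z$. Elements with $\phi=-1$ are called *reflections*. Since $U_{n+2}(V,w)\cong U_n(V,w\phi)$, it suffices to compute $U_0$ and $U_3$. We write $A^\infty$ for a countably infinite direct sum of copies of $A$.

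### The even groups

Let $\Gamma$ be the central extension of $V$ by $\pm1$ consisting of the matrices
$$\pm\begin{pmatrix}g&0\\0&w(g)g\end{pmatrix}\quad(g\in V_+),\qquad \pm\begin{pmatrix}0&g\\w(g)g&0\end{pmatrix}\quad(g\notin V_+).$$
Choose $z_0$ of positive degree that is central in $\Gamma_+$ and inverted by reflections. Put $z=z_0^{4|F|}$ and $N=\deg z$, and let $N'$ be the odd part of $N$. The group $G=\Gamma/\langle z\rangle$ is finite.

For $\gamma\in G_+$ of odd order, let $S_\gamma$ be a Sylow 2-subgroup of
$$C^*(\gamma)=\{g\in G:g\gamma g^{-1}=\gamma^{\phi(g)}\}.$$
Call the $G_+$-conjugacy class of $\gamma$ *real* if $S_\gamma$ contains a reflection. A *test* for a real class is a homomorphism $\rho$ from $S_\gamma$ to a semidihedral 2-group that sends $-1$ to the central involution and sends no reflection to an element of order four. A real class is *free* if it has no test. It is *exceptional* if it has a test, but none with $\rho(S_\gamma\cap G_+)$ abelian.

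**Theorem A.** *$U_0(V,w)$ is an $\mathbb F_2$-vector space with basis $A(\gamma,n)$, where $\gamma$ runs over the free classes and $n$ over the positive odd integers with $n\equiv\deg\gamma\pmod{N'}$.*

The elements $A(\gamma,n)$ are constructed in §3.

### The odd groups

Characters take values in $\overline{\mathbb Q}_2$, and $I\subset\mathrm{Gal}(\overline{\mathbb Q}_2/\mathbb Q_2)$ is the inertia group. For $\chi\in\mathrm{Irr}(F)$ and $g_i\in V_i-F$, put
$$(\iota_i\chi)(f)=w(f)\chi(g_if^{-1}g_i^{-1}),\qquad \epsilon_i(\chi)=\frac1{|F|}\sum_{g\in V_i-F}w(g)\chi(g^2).$$
An *end* is a pair $(\chi,i)$ with $\iota_i\chi=\chi$. Its sign is $\epsilon_i(\chi)=\pm1$. An orbit of the two involutions $\iota_1,\iota_2$ is either a *string*, with two ends, or a *cycle*, with none.

* A cycle is *ramified* if $\iota_i\chi\in I\chi$ for some $i$ and some member $\chi$.
* A string has a field of definition $K$ over $\mathbb Q_2$, and a length $\ell$ (its number of members) with odd part $\ell'$. It is *critical* if both ends are positive and $K(\sqrt{-1})/K$ is a ramified quadratic extension.
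* A critical string is *integral* if an irreducible character of $V_+$ with finite image lying over it has all its absolute values in $|K|$.

**Theorem B.** *If there is no positive end and no ramified cycle, then $U_3(V,w)=0$. Otherwise:*

1. *$U_3(V,w)\cong(\mathbb Z/2)^\infty$ if every critical string is integral and*
$$\sum_{I\text{-orbits of critical strings}}N'/\ell'=\#\{\text{exceptional classes}\};$$
2. *$U_3(V,w)\cong(\mathbb Z/2)^\infty\oplus(\mathbb Z/4)^\infty$ in all other cases.*

**Corollary C.**

1. *For all $(V,w)$, both $U_0\oplus U_3$ and $U_1\oplus U_2$ are infinitely generated.*
2. *If $w=1$, then $U_0=0$ and $U_3\cong(\mathbb Z/2)^\infty\oplus(\mathbb Z/4)^\infty$.*
3. *Let $F$ be any finite group with trivial orientation. Then $\mathrm{UNil}_2^{\langle-\infty\rangle}(\mathbb ZF;\mathbb ZF,\mathbb ZF)\cong(\mathbb Z/2)^\infty$. The corresponding $\mathrm{UNil}_1$ vanishes exactly when $F$ has no symplectic irreducible character and no non-real irreducible $\chi$ with $\bar\chi\in I\chi$. If $F$ is a 2-group, $\mathrm{UNil}_1$ has elements of order four exactly when $F$ has a symplectic irreducible character.*
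4. *For a hyperbolic group $\Pi$, the assembly map to $L_*^{\langle-\infty\rangle}(\mathbb Z\Pi)$ for the family of finite subgroups is an isomorphism exactly when no element of infinite order is conjugate to its inverse.*

The proof adapts Wall's arithmetic method for finite groups [W2], with Tate algebras in place of local fields.

## 2. An exact sequence

Unless decorated, $L_n$ denotes quadratic $L$-theory of projective modules. We use the following published results.

* **(F1)** If $R$ is complete with respect to an involution-invariant ideal $\mathfrak a$, then $L_n(R)\cong L_n(R/\mathfrak a)$ [W1]. Odd $L$-groups of semisimple rings vanish [R1].
* **(F2)** Let $R\to Q$ be a localization at central self-adjoint non-zero-divisors that is surjective on $K_0$. Then $\ker(L_{2k-1}R\to L_{2k-1}Q)$ is the Witt group of split $(-1)^k$-quadratic linking forms modulo boundaries [R2, §3.4].
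* **(F3)** $L^{\langle-\infty\rangle}$ has Mayer–Vietoris sequences for localization–completion squares. It is homotopy invariant on rings containing $1/2$. See [R2, 6.3.1] and [K1, §2].
* **(F4)** $K_i(\mathbb ZV_+)=0$ for $i<-1$, and $K_{-1}(\mathbb ZF)\to K_{-1}(\mathbb ZV_+)$ is onto [FJ].
* **(F5)** Let $q$ be a power of two. If $0\ne f\in\mathbb F_q[X]$ has only odd exponents and $q$ is large compared with $\deg f$, then $\mathrm{Tr}_{\mathbb F_q/\mathbb F_2}f$ is a nonzero function on $\mathbb F_q$. This follows from Weil's bound.

We write $\mathbb Z_q\subset\mathbb Q_q$ for the unramified extensions with residue field $\mathbb F_q$. Elements $\xi\in\mathbb F_q^\times$ are identified with their Teichmüller lifts. Put $\wp(c)=c^2-c$.

### The ring $T$

Give $M_2(\mathbb ZV)$ the involution that applies $g\mapsto w(g)g^{-1}$ to the entries and transposes in the antidiagonal. It interchanges the diagonal idempotents $e_1,e_2$ and inverts the elements of $\Gamma$. Let $a_0,b_0\in\Gamma$ lie over reflections in $V_1,V_2$, with $\deg(a_0b_0)=1$. Put
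$$s=e_1a_0+e_2b_0,\qquad T_0=\mathbb ZF\,e_1\oplus\mathbb ZF\,e_2,\qquad T=\bigoplus_{j\ge0}T_0s^j.$$
The ring $T[s^{-1}]$ is spanned by the $e_ig$ with $g\in\Gamma$. For $g\in\Gamma_+$, the element $e_1g$ has degree $2\deg g$.

Connolly and Koźniewski [CK] identify $\mathrm{UNil}^h_{2k}$ with the $L$-group of a twisted polynomial category. For our bimodules, this is the category of $T$-modules induced from pairs of free $\mathbb ZF$-modules. The odd and lower UNil groups are defined as Shaneson summands for $V\times\mathbb Z^m$. Applying their theorem to these groups gives
$$U_n(V,w)\cong L_n^{\langle-\infty\rangle}(T).$$

More generally, call a twisted polynomial ring $\bigoplus T_0s^j$ with a graded involution *admissible* over a base ring if:

* $T_0$ is finite free over the base;
* $T_0$ has central idempotents $e_1+e_2=1$, interchanged by $s$ and by the involution;
* some $\mathbf z\in T_0^\times s^m$ with $m>0$ is central and self-adjoint.

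Our ring is admissible, with $\mathbf z=e_1z+e_2z^{-1}$. Every admissible ring has $L_*(T_0)=0$.

### Blocks and pencils

Suppose $T$ is admissible and $T_0$ is semisimple over $\mathbb F_2$ or $\mathbb Q_2$. Call the simple factors of $T_0$ *vertices* and the simple bimodule summands of $T_1$ *arrows*. They form oriented polygons, which split $T$ into *blocks*. Only self-dual blocks contribute to $L$-theory. On such a block the involution reflects the polygon, fixing no vertex and two arrows.

Choosing primitive idempotents in dual pairs gives a hermitian Morita equivalence to a *basic* ring, whose vertices are division algebras. At a vertex $e$ we then have $eTe=D[t;\sigma]$, where $t$ goes once around the polygon. The two fixed arrows induce automorphisms $\tau_1,\tau_2$ of order at most two of the centre $E$ of $D$, and $\sigma|_E=\tau_1\tau_2$. By Skolem–Noether, the centre of the block is $K[x]$, with $K=E^\sigma$ and $x$ homogeneous.

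Put $\Lambda=T$ over $\mathbb F_2$, and $\Lambda=T\otimes_{\mathbb Q_2[\mathbf z]}\mathbb Q_2\langle\mathbf z\rangle$ over $\mathbb Q_2$. A *pencil* is a nonsingular form on $\Lambda\otimes_{T_0}M$ whose symmetrization is $\lambda_0(1+\nu)$, where $\lambda_0$ has degree zero and $\nu:M\to T_1\otimes M$. Nonsingularity says that $\nu$ is nilpotent over $\mathbb F_2$, and topologically nilpotent over $\mathbb Q_2$.

A $\nu$-stable, $\lambda_0$-isotropic submodule $M'$ gives a sublagrangian of the symmetrization. Reducing by it leaves a hermitian pencil on $M'^\perp/M'$. Since $e_iM$ is isotropic, a nonzero such $M'$ exists whenever $\ker\nu\ne0$.

**Lemma 1.** *The ring $\Lambda$ is hereditary, $L_{\rm odd}(\Lambda)=0$, and every element of $L_0(\Lambda)$ is represented by a pencil. Over $\mathbb Q_2$, $L_0(\Lambda)$ injects into the Witt group of the ring of fractions.*

*Proof.* The twisted polynomial ring $T$ is hereditary. So is $\Lambda$, because its completions at the maximal ideals of the principal ideal domain $\mathbb Q_2\langle\mathbf z\rangle$ are completions of $T$. The injectivity follows by intersecting a lagrangian with a lattice.

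A $\Lambda$-module $M$ of finite length is finite over $T_0$. It has the resolution obtained by base change from
$$0\to T\otimes T_1\otimes M\xrightarrow{\ \delta\ }T\otimes M\to M\to0,\qquad \delta(1\otimes u\otimes m)=u\otimes m-1\otimes um.\tag{1}$$
For a primitive idempotent $e\in T_0$, the ring $e\Lambda e\subset D[[t;\sigma]]$ is a domain. Thus $\Lambda e$ becomes simple over the ring of fractions. Every projective module therefore contains an induced module with quotient of finite length. Hence $K_0(\Lambda)=K_0(T_0)$, and this maps onto $K_0$ of the ring of fractions.

After adding hyperbolic forms, any form lives on an induced module. Over $\mathbb Q_2$ we may take it to be polynomial, since sufficiently close forms are isometric by the binomial series. Higman linearization now gives a pencil. Explicitly, if the top term has degree $m\ge2$, write it as $X^*Y$ with $X,Y$ of degrees $m-1,1$. Add a hyperbolic form and substitute $(v,h,h')\mapsto(v,h+Xv,h'-Yv)$. This lowers the degree.

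By (F1) and (F2), it remains to show that each split quadratic linking form on $M$ is a boundary. It suffices to do so over $T$; the construction is a twisted version of Ranicki's in [R2, §5.1].

Expansion in $s^{-1}$ splits the ring of fractions of $T$ as $Q=T\oplus Q_{<0}$, compatibly with the involution and the $T_0$-bimodule structure. Lift the linking form and its quadratic function to $Q_{<0}$. Extend them to a $Q$-valued quadratic form on $T\otimes M$, with symmetrization $\lambda$. This form is integral on $\operatorname{im}\delta$, and
$$\lambda(\delta(1\otimes u\otimes m),m')=u\,\lambda_{-1}(m,m'),$$
where $\lambda_{-1}$ is the term of degree $-1$. A submodule of $Q/T$ whose terms of degree $-1$ all vanish is zero. So $\lambda_{-1}$ is nonsingular. Thus $T\otimes M$ is the dual lattice of $\operatorname{im}\delta$, and (1) exhibits the linking form as a boundary. ∎

Return to the integral ring $T$. Let $\widehat T$ be its 2-adic completion, and put $\Lambda=\widehat T[1/2]$ and $H=L_0(\Lambda)$.

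**Proposition 2.** *There is an exact sequence*
$$0\to U_0(V,w)\to L_0(\widehat T)\to H\to U_3(V,w)\to0.$$

*Proof.* Apply (F3) to the square $T,\widehat T,T[1/2],\Lambda$. The map $T\to T[X]$ that multiplies $T_j$ by $X^j$ is a homotopy between the identity and the projection to $T_0$. So $L_*^{\langle-\infty\rangle}(T[1/2])=0$.

We have $T[s^{-1}]\cong M_2(\mathbb ZV_+)$. By (F4) and the twisted Bass–Heller–Swan decomposition, the negative $K$-groups of $T$ are those of $T_0$. The ring $\Lambda$ is regular, so the $K$-theory Mayer–Vietoris sequence gives the same statement for $\widehat T$. On these groups duality interchanges two summands, so their Tate cohomology vanishes. By the Rothenberg sequences we may use projective $L$-groups for $T,\widehat T,\Lambda$.

Finally, $L_{\rm odd}(\Lambda)=L_{\rm odd}(\widehat T)=0$ by Lemma 1 and (F1). ∎

Let $J$ be the image of $L_0(\widehat T)$ in $H$, so that $U_3=H/J$.

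## 3. The Arf invariant

Let $T$ be admissible over $\mathbb F_2$, and let $T_+$ be its ideal of positive degree. Put
$$C(T)=T_+/([T,T_+]+\wp T_+).$$
Let $\widehat C(T)$ be the group of self-adjoint elements of $C(T)$ modulo the elements $c+\bar c$. Both groups are graded by *weight*, the odd part of the degree.

Let $e$ be an idempotent in $e_1T_0$ or $e_2T_0$. For self-adjoint $\alpha\in eT\bar e$ and $\beta\in\bar eTe$, write $[\alpha,\beta]$ for the class of the quadratic form $e+\alpha+\beta$ on $Te\oplus T\bar e$.

**Proposition 3.** *There is an injection $\theta:L_0(T)\to\widehat C(T)$ with $\theta[\alpha,\beta]=\alpha\beta$. It is characterized by*
$$\mathrm{Arf}(h\otimes W)=\mathrm{tr}_W\,\theta(h)\tag{2}$$
*for all finite-dimensional representations $W$ over fields of characteristic two with an invariant nonsingular symmetric form. In particular, it is natural for ring maps preserving the involution and $T_+$.*

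*Proof.* We have $\mathrm{Arf}([\alpha,\beta]\otimes W)=\mathrm{tr}_W(\alpha\beta)$, because $\sum A_{ii}B_{ii}=\mathrm{tr}(AB)$ for symmetric matrices in characteristic two.

*The semisimple case.* We may assume $T$ is a basic self-dual block, with centre $k[x]$. Modulo commutators, $T_+$ is spanned by the $Et^j$ with $\sigma^j=1$, and the only remaining relation is $\sigma(c)t^j=ct^j$. So the reduced trace identifies $C(T)$ with
$$xk[x]/\wp=\bigoplus_{j\text{ odd}}kx^j.$$
If the involution moves $k$, then $\widehat C(T)=0$. Otherwise a splitting representation over $\bar k(x)$ detects all of $\widehat C(T)$.

By repeated reduction, the symmetrization of any pencil has a lagrangian. Being even, it is hyperbolic. Hence the classes $[\alpha,\beta]$, with $e$ primitive, generate $L_0(T)$. This proves the existence and uniqueness of $\theta$.

For injectivity we use the familiar relations (compare [Wo] and [CD, Lemma 4.3]). The symbol is symmetric and biadditive, it vanishes if $\alpha=c+\bar c$, and
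$$[p\alpha\bar p,\beta]=[\alpha,\bar p\beta p],\qquad[\alpha,\beta]=[\alpha,\beta\alpha\beta].\tag{3}$$
Indeed, an elementary change of basis gives
$$[\alpha_1,\beta_1]+[\alpha_2,\beta_2]=[\alpha_1,\beta_1+\bar p\beta_2p]+[\alpha_2+p\alpha_1\bar p,\beta_2].$$
This implies biadditivity and the first relation. The second comes from replacing the hyperbolic basis $v,v'$ by $v,v'+\beta v$.

A homogeneous self-adjoint $\alpha$ has the form $pu\bar p$, with $u$ self-adjoint in a fixed arrow. If that arrow has $\tau_i\ne1$, then $u=c+\bar c$. If $\tau_i=1$, we may use one chosen generator $u$, since the finite field $E$ is perfect. Thus $L_0(T)$ is generated by the subgroups $L_u=\{[u,\beta]\}$ for the fixed arrows with $\tau_i=1$.

Fix such a $u\in eT_1\bar e$. Define an involution on $R=eTe=E[t;\sigma]$ by $r^\dagger u=u\bar r$. It fixes $E$, and we may take $t^\dagger=t$. Write $\langle u\beta\rangle=[u,\beta]$. This symbol is additive on self-adjoint elements of $tR$, and it kills $r+r^\dagger$. By (3), $\langle r^2\rangle=\langle r\rangle$ and $\langle pp^\dagger\rangle=\langle p^\dagger p\rangle$ for $p\in tR$.

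If $\sigma=1$, these relations reduce the symbols to $\bigoplus_{j\text{ odd}}Et^j$. If $\sigma\ne1$, they reduce them to $\bigoplus_{j\text{ odd}}(E/(\sigma-1)E)t^{2j}$. In both cases the reduced trace is injective, so $\theta$ is injective on $L_u$. If both fixed arrows $u,u'$ have $\tau_i=1$, then $\sigma=1$. For odd $j$, the middle arrow of $\beta$ is then $u'$, and (3) gives $L_u=L_{u'}$. So $\theta$ is injective.

*The general case.* Neither $L_0$ nor $C$ changes when we divide by the nilpotent ideal generated by $\mathrm{rad}\,T_0$. Neither side of (2) changes when $W$ is reduced by an invariant isotropic subspace. After all such reductions, $W$ is semisimple and is killed by that ideal. ∎

### A basis

Return to our integral ring $T$. The group $C(T/2)$ has as a basis the elements of positive degree in $V_+$, modulo conjugacy and squaring. To such an element of degree $2^jn$, with $n$ odd, attach the pair $(\gamma,n)$, where $\gamma^{2^j}$ is the odd-order part of its image in $G_+$. The basis is thereby indexed by the odd-order classes $\gamma$ and the positive odd $n\equiv\deg\gamma\pmod{N'}$. The involution fixes $(\gamma,n)$ exactly when $\gamma$ is real.

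Fix such a pair with $\gamma$ real, and let $2^j$ be the 2-part of $N$. Let $g\in\Gamma_+$ have degree $2^jn$ and image $\gamma^{2^j}$. Let $Y$ be the preimage in $\Gamma$ of $\langle\gamma\rangle S_\gamma$. Since $\Gamma$ embeds in $G\times D_\infty$, the element $g$ is central in $Y_+$ and is inverted by the reflections of $Y$.

Let $P/\langle g\rangle$ be a Sylow 2-subgroup of $Y/\langle g\rangle$. Then $P$ has odd index in the preimage of $C^*(\gamma)$, and it projects onto $S_\gamma$. Its subgroup $F_P$ of degree zero is a finite 2-group, independent of $n$.

Consider the action of $P$ on the Bass–Serre line of $V$. Let $a,b\in P$ be reflections whose fixed vertices are nearest to the base edge, on the $V_1$ side and the $V_2$ side respectively. Then
$$P=\langle F_P,a\rangle*_{F_P}\langle F_P,b\rangle,$$
and suitable 2-power powers of $ab$ and $g$ agree. The elements $e_iF_P$, $e_1a$ and $e_2b$ generate an admissible ring $T_P\subset T$.

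Modulo the radical of $(T_P/2)_0$, the elements $e_1a$ and $e_2b$ are self-adjoint. So
$$e_1+e_1a+e_2b\tag{4}$$
is a nonsingular quadratic form of rank one over $\widehat T_P$. Its class $A_P$ satisfies $\theta(A_P)=e_1ab=e_1g$ in $\widehat C(T_P/2)$. In particular, it depends only on the cosets $aF_P$ and $bF_P$.

Define $A(\gamma,n)$ to be the image of $A_P$ in $L_0(\widehat T)$. Proposition 3 gives:

**Proposition 4.** *The $A(\gamma,n)$ with $\gamma$ real form an $\mathbb F_2$-basis of $L_0(\widehat T)$.* ∎

## 4. Proof of Theorem A

Write $S=S_\gamma$. A test $\rho$ has one of three types.

* **I.** Every reflection has image of order at most two. Then reflections invert $\rho(S_+)$, which is abelian.
* **II.** $\rho(S)=\langle b\rangle$ is cyclic of order at least 8, and $\rho(S_+)=\langle b^2\rangle$.
* **III.** $\rho(S)=\langle a,b\rangle$, where $a,b$ are images of reflections, $a^2=1$, $b$ has order at least 8, and $aba=\pm b^{-1}$. Here $\rho(S_+)=\langle b^2,ab\rangle$ is nonabelian.

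To see this, suppose some reflection has image $b$ of order at least 8. Then $\rho(S_+)$ has index two, since otherwise some reflection would have image of order four. So $b$ generates the intersection of $\rho(S)$ with the cyclic maximal subgroup. Any image of a reflection outside that subgroup is an involution.

For a root of unity $\zeta$ of 2-power order at least four, put $\pi_\zeta=2+\zeta+\zeta^{-1}$. This is a uniformizer of $\mathbb Q_q(\zeta+\zeta^{-1})$. For $c$ in this field,
$$\mathrm N(1+(1+\zeta)c)=1+\pi_\zeta(c+c^2).\tag{5}$$
So, for integral $c$, the unit $1+\pi_\zeta c$ is a norm from $\mathbb Q_q(\zeta)$ exactly when the residue of $c$ has trace zero.

For $\xi\in\mathbb F_q^\times$, let $\xi_*$ be the automorphism of $T\otimes\mathbb Z_q$ that multiplies degree $j$ by $\xi^j$.

**Lemma 5.** *Suppose $h\in L_0(\widehat T)$ has nonzero coefficient at $A(\gamma,n)$, and $\gamma$ has a test. Then the image of $h$ in $H$ is nonzero. If the test has type I or II, the image is not in $2H$.*

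*Proof.* Let $q$ be a large even power of two, and let $\bar S$ be the image of $(\rho,\phi)$. Form the crossed product $(\mathbb Z_qe_1\oplus\mathbb Z_qe_2)\rtimes\bar S$, and let $B$ be its quotient identifying the group element $-1$ with the scalar $-1$. Modulo its radical, $B$ is $M_2(\mathbb F_q)$. Hence $L_0(B)=\mathbb Z/2$, detected by the Arf invariant.

Induction from $P$ to $\Gamma$, preceded by $\xi_*$, gives a map of rings with involution $\widehat T\to M_m(B)$, where $m=[\Gamma:P]$. Modulo the radical, the trace of $e_1g'$ is
$$\xi^{2\deg g'}\,\big|(\Gamma_+/P_+)^{g'}\big|.$$
Represent each class of weight $n$ by a $g'$ with $\deg g'=\deg g$ and with image of odd order. The only such element in $P_+$ is $g$. So the fixed-point count is odd for the class of $g$, and zero for the other classes of weight $n$. By (2) and (F5), $h$ maps to the generator of $L_0(B)$ for some $\xi$.

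This generator is $e_1+e_1r+c\,e_2r$, where $r$ is any reflection and $c\in\mathbb F_q$ has trace one. We show that it survives over $B[1/2]$.

In type I, choose a character $\chi$ of $\bar S_+$ with $\chi(-1)=-1$. The induced representation is orthogonal. It sends the generator to $X^2+XY+cY^2$ over $\mathbb Q_q(\chi)$, whose discriminant $1-4c$ is not a square.

In type II, take $r=b$ and $\zeta=b^2$. We obtain a binary hermitian form over $\mathbb Q_q(\zeta)$ with discriminant $1-c\pi_\zeta$. By (5), this is not a norm.

In both cases all pencils map to forms of even rank, so the discriminant kills $2H$.

In type III, take $r=a$ and $\zeta=b^2$. Then $B[1/2]=M_2(D)$, where $D$ is a quaternion algebra over $\mathbb Q_q(\zeta+\zeta^{-1})$. It is split, since $q$ is an even power of two. The generator is $\langle2a\rangle\otimes\langle1,-(1-4c)\rangle$.

The involution $d\mapsto a\bar da$ of $D$ fixes $1$, $\sqrt{-1}$ and $\kappa=a(b+b^{-1})$. It negates $\sqrt{-1}\,\kappa$, whose square is $\pm\pi_\zeta$. Thus $\langle2a\rangle$ corresponds to a binary quadratic form whose determinant has odd valuation. Its product with the unramified norm form $\langle1,-(1-4c)\rangle$ is anisotropic. ∎

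**Lemma 6.** *If $\gamma$ is free, then $A(\gamma,n)$ maps to zero in $H$. If $\gamma$ is exceptional, then it maps into $2H$.*

*Proof.* We prove this for $A_P$, in each self-dual block of $T_P\otimes\mathbb Q_2$. Divide $P$ by the subgroup of $F_P$ that acts trivially on the block. Let $\bar F$ be the resulting quotient of $F_P$. Note that $P$ acts on $\bar F$ through a finite 2-group.

*Step 1: $\bar F$ contains a $P$-normal four-group.* Any involution of $\bar F$ centralized by $P$ lies in the central field of the block, so equals $-1$. Hence the four-group is $\langle-1,c\rangle$.

If $P_+$ centralized $c$, then $c$ or $c(e_1-e_2)$ would be central, and hence equal to $\pm1$. This is false for $c$, and the second element is skew-adjoint. So an element of $P_+$ interchanges the idempotents $\varepsilon=(1+c)/2$ and $1-\varepsilon$.

Adjoin $\varepsilon$ to the image of $T_P\otimes\mathbb Z_2$. This gives an admissible order in the block. Over this order,
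$$\theta(A_P)=e_1g\varepsilon+e_1g(1-\varepsilon)=0,$$
because the two terms are conjugate. So $A_P$ vanishes in this block.

*Step 2: there is no such four-group.* Then $\bar F$ is cyclic, dihedral, semidihedral or generalized quaternion [Be, Lemma 1.4]. Let $C=\bar F$ in the cyclic case. Otherwise let $C$ be a $P$-normal cyclic subgroup of index two. Elements of $\bar F-C$ act on $C$ by an exponent congruent to $-1$ modulo 4, which is not a square. Therefore every reflection $r$ has $r^2\in C$.

If some reflection has square $-1$, we can choose $a$ or $b$ with this property. Then $a+a^{-1}$ or $b+b^{-1}$ is zero, and (4) is hyperbolic in the block. So assume there is no such reflection.

Let $r$ act on $C$ by the exponent $m$. The squares of the elements of $rC$ form the coset $r^2C^{1+m}$. This contains $-1$ if $|C|\ge8$ and $m=|C|/2\pm1$. Only two kinds of reflection remain:

* (i) $r$ inverts $C$, and $r^2=1$;
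* (ii) $r$ centralizes $C$, $|C|\ge4$, and $r^2$ generates $C$.

If $\bar F=C$, both vertex groups embed, compatibly on $C$, in the dihedral group of order $4|C|$.

If $\bar F\ne C$, each vertex group contains reflections of both kinds. Fix a generator $\zeta$ of $C$ and an element $f\in\bar F-C$. Each vertex group is obtained from $\bar F$ by adjoining an $r$ that centralizes $C$, with $r^2=\zeta$ and $(rf)^2=1$. The two vertex groups are therefore isomorphic over $\bar F$, and they are dihedral or semidihedral.

In each case we obtain a homomorphism $\rho$ on $P$ with the properties of a test. Its image has exponent dividing the 2-part $2^k$ of $4|F|$.

We check that $\rho$ factors through $S_\gamma$. The kernel of $P\to S_\gamma$ is infinite cyclic, and the degree of its generator is divisible by the 2-part of $N$. Write $z=z_1^{2^k}$, with $z_1$ a power of $z_0$. Some odd power $z_1^m$ lies in $P$. Then $\rho(z^m)=1$, and $z^m$ is an odd power of that generator. So $\rho$ kills the kernel.

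Thus $\gamma$ has a test, which proves the first assertion.

*Step 3: $\gamma$ is exceptional.* Both kinds of reflection must occur, since otherwise the test just constructed can be taken of type I or II. By symmetry, we may choose $a$ of kind (i) and $b$ of kind (ii). Put $\zeta=b^2$, $\beta=b+b^{-1}$ and $\kappa=\beta a$. Then $\kappa^2=\pi_\zeta X$, where $X=(ba)^2$.

For $m=1,2$, consider the hermitian pencils $p_m=1+m\,e_1a+e_2\beta$. The class $A_P$ maps to $p_2$. We show that $p_2=2p_1$, working over the ring of fractions by Lemma 1.

Diagonalizing and scaling by $\beta$ turns $p_m$ into $\langle1,-(1-m\kappa)\rangle$. The scaled involution fixes $\kappa$ and inverts $\zeta$. Also $\kappa$ anticommutes with $i=\sqrt{-1}\in C$.

By Hensel's lemma, there is $\mu\equiv1\pmod{\pi_\zeta}$ in $\mathbb Z_2[\pi_\zeta]\langle X\rangle$ with $\mu(1-\mu)=\kappa^2$. Then $1-2\kappa=\mu(1-\kappa/\mu)^2$, so $p_2=\langle1,-\mu\rangle$. On the other hand,
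$$\langle1-\kappa,1-\kappa\rangle\cong\langle1-\kappa,1+\kappa\rangle\cong\langle2,2(1-\kappa^2)\rangle\cong\langle1,\mu\rangle.$$
The first isometry uses conjugation by $i$. The last uses $2=\mathrm N(1+i)$, the identity $1-\kappa^2=\mu+(1-\mu)^2$, and (5). Hence $2p_1=\langle1,-\mu\rangle=p_2$. ∎

Theorem A follows from Propositions 2 and 4 and Lemmas 5 and 6. We have also proved:
$$J\cap2H\text{ has as a basis the images of the }A(\gamma,n)\text{ with }\gamma\text{ exceptional}.\tag{6}$$

## 5. The blocks of $H$

Write $H=\bigoplus H_{\mathfrak b}$, over the self-dual blocks $\mathfrak b$ of $T\otimes\mathbb Q_2$.

Over $\overline{\mathbb Q}_2$, the vertices under $e_1$ in a block form an orbit of $\iota_1\iota_2$ on $\mathrm{Irr}(F)$. The self-dual blocks correspond to strings, and their fixed arrows correspond to ends. A computation in the group basis shows that the involution has trace $\epsilon_i(\chi)\chi(1)$ on the arrow $(\chi,i)$. So it acts by $\epsilon_i(\chi)$ on the corresponding one-dimensional basic arrow. Consequently $\bar x=\pm x$, with sign the product of the two end signs. Also $\deg x=2\ell$.

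A self-dual block over $\mathbb Q_2$ is therefore of one of two sorts.

* *The involution fixes $K$.* The block corresponds to a Galois orbit of strings with field $K$. Call it *orthogonal*, *mixed* or *symplectic* according as it has two, one or no positive ends. Put $K_0=K$. At least one $\tau_i$ is trivial, so $[E:K]\le2$.
* *The involution moves $K$*, with fixed field $K_0$. Call the block *unitary*, and normalize $\bar x=x$ by Hilbert's Theorem 90. Here $D=E$, since a local division algebra with an involution of the second kind is commutative.

In the unitary case $E/K_0$ is quadratic or biquadratic, because $E/\mathbb Q_2$ is abelian. The extension $K/K_0$ is ramified exactly when some $\tau_i$ lies in the inertia group. So a ramified unitary block exists exactly when a ramified cycle does.

**Lemma 7.** *We have $4H=0$. Also $H_{\mathfrak b}=0$ for symplectic and unramified unitary blocks, and $2H_{\mathfrak b}=0$ unless $\mathfrak b$ is critical.*

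*Proof.* Suppose $\mathrm{End}(M,\nu)$ contains an element $c$, integral over $\mathbb Z_2$, with $c+c^*=1$. Then the pencil is hyperbolic. To see this, solve $f+cc^*f^2=X$ in $X\mathbb Z_2[cc^*][[X]]$. Substituting $X=\nu$ gives
$$1+\nu=(1+cf(\nu))^*(1+cf(\nu)).$$
Such a $c$ exists in split or unramified quadratic algebras with conjugation, and in local quaternion algebras with their canonical involution. This disposes of unramified unitary blocks. It also shows that $\langle1,1,1,1\rangle$ kills $H$.

By sublagrangian reduction, $H_{\mathfrak b}$ is generated by pencils with $(M,\nu)$ simple and $\nu$ bijective. Such a pair is a simple module over $T[s^{-1}]$. Its endomorphism ring $\Delta$ is a local division algebra with involution, whose centre is a quotient of $K[x]$ as a ring with involution. There are three cases.

*Symplectic involution.* Then $\Delta$ is a quaternion algebra with its canonical involution, and the pencil is zero.

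*Unitary involution.* Then the block is unitary or mixed, and $\Delta$ is a field. The adjoint algebra of a binary hermitian form contains a quaternion algebra with its canonical involution. So twice the pencil is zero.

*Orthogonal involution.* Then an absolutely simple pencil splits off over $\overline{\mathbb Q}_2$. It has dimension one at each basic vertex, so both fixed arrows contain nonzero self-adjoint elements. The block is therefore orthogonal.

If $\Delta$ is a quaternion algebra, then $\langle1,1\rangle$ is hyperbolic over $\Delta$, because these forms are classified by rank and discriminant [Sc, Ch. 10]. If $\Delta$ is a field and the block is not critical, then $\langle1,1\rangle$ is a split or unramified norm form. In both cases twice the pencil is zero. ∎

## 6. Discriminants

Let $\mathfrak b$ be orthogonal, mixed or unitary. The self-adjoint part of its centre is $K_0[y]$, where $y=x^2$ in the mixed case and $y=x$ otherwise. Let $v$, $\pi$ and $k$ be the normalized valuation, a uniformizer and the residue field of $K_0$.

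Define $v(y)\in\mathbb Q$ by requiring $v(\mathbf z)=0$. The self-adjoint centre of $\Lambda_{\mathfrak b}$ consists of the power series that converge on the *closed disc* $v(\eta)\ge v(y)$. The *open disc* is $v(\eta)>v(y)$. A *point* means a nonzero $\eta$ in a specified finite extension $L$ of $K_0$.

A critical string is integral exactly when $v(x)\in\mathbb Z$. Indeed, the reduced traces of elements of $V_+$ are monomials $cx^j$ with $c\in K$, and a nonzero one with $j=1$ occurs. Representations with finite image have parameter of valuation $v(x)$.

For a pencil $h$ put
$$d(h)=\mathrm{Nrd}(1+\nu).$$
This is a unit with constant term one. Since $\lambda_0$ is hyperbolic, it is the usual signed discriminant. At a point $\eta\in L$ of the closed disc, it gives a homomorphism from $H_{\mathfrak b}$ to a group of exponent two:

* the square class of $d(h)(\eta)$, in the orthogonal case;
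* the Hilbert symbol $(d(h)(\eta),\eta)_L$, in the mixed case;
* the norm residue symbol of $d(h)(\eta)$ for $KL/L$, in the unitary case.

**Lemma 8.** *At points of the open disc these invariants vanish on $J$. For $h$ in an orthogonal block, $(d(h)(\eta),-1)_L=1$ on the closed disc if $2h=0$, and on the open disc if $2h\in J$.*

*Proof.* By (F1), the ring $T^\circ=\prod_j(T_j\otimes\mathbb Z_2)$ has the $L$-groups of its part of degree zero, and these vanish. So $J$ dies over $T^\circ[1/2]$. Evaluation in the open disc factors through this ring.

For the second assertion, let $\mathcal K$ be the fraction field of the centre of the block of $\Lambda$, or of $T^\circ[1/2]$ respectively. Let $\mathcal A$ be the resulting central simple $\mathcal K$-algebra; it has exponent at most two.

Over a splitting field, $2h$ has Clifford invariant $(d(h),-1)$. By Amitsur's theorem on generic splitting fields, the class $(d(h),-1)\in\mathrm{Br}\,\mathcal K$ is therefore $0$ or $[\mathcal A]$. Over $K((x))$, the element $d(h)$ is a square. But $\mathcal A$ keeps its index there, since $D((t;\sigma))$ is a division ring. So the class is zero. Now specialize at $\eta$. ∎

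**Lemma 9.** *If there is a positive end, then the elements of order two in $U_3$ have infinite image in $U_3/2U_3$.*

*Proof.* Take an orthogonal or mixed block. Choose an extension $K'/K$ of 2-power degree that contains $E$ and $\sqrt{-1}$ and splits $D$. Over $K'$, let $u$ generate a positive arrow.

Choose $n$ such that $n$ and $nv(y)$ are even integers, and put $X=y^n/\pi^{nv(y)}$. For a uniformizer $\pi'$ of $K'$, consider the hermitian form
$$\begin{pmatrix}u&1\\1&\pi'Xu^{-1}\end{pmatrix}.$$
It has order at most two, since $-1$ is a square in $K'$. Its transfer $h_n\in H_{\mathfrak b}$ has discriminant
$$\mathrm N_{K'/K}(1-\pi'X)=1+\pi f(X),\qquad f(0)=0.$$

We can choose $\pi'$ so that the reduction $\bar f$ is nonzero. Indeed, let $e$ be the ramification index. Multiplying $\pi'$ by $\xi$ makes the coefficient of $X^e$ in $\bar f$ the residue field trace of $c\xi^e$, for a fixed $c\ne0$. Since $e$ is a power of two, this is nonzero for some $\xi$.

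Let $j$ be the order of vanishing of $\bar f$ at zero. Choose an odd $m>jn$, and put
$$L=K(\pi^{1/m}),\qquad\eta=\pi^{(\lfloor mv(y)\rfloor+1)/m}.$$
Then $v_L(X(\eta))$ is even and lies in $(0,n]$. Hence $d(h_n)(\eta)-1$ has odd valuation
$$l=m+j\,v_L(X(\eta))<v_L(4).$$
So $d(h_n)(\eta)$ is not a square.

In the mixed case, choose $c\in L$ with $v_L(c)=v_L(4)-l$ and $(d(h_n)(\eta),1+c)_L=-1$. Since $n$ is even, replacing $\eta$ by $\eta(1+c)$ changes $d(h_n)(\eta)$ only in valuation greater than $v_L(4)$. Its square class is unchanged. So the mixed invariant is $-1$ at one of these two points.

Thus each $h_n$ is detected in the open disc. At each fixed point of that disc, $d(h_n)\to1$ as $n\to\infty$. A sufficiently sparse subsequence therefore has a triangular matrix of invariants. By Lemma 8, it is independent in $U_3/2U_3$. ∎

For the rest of this section, let $\mathfrak b$ be ramified unitary or critical. Put $K_1=K$ in the first case and $K_1=K(\sqrt{-1})$ in the second. Let $\delta\ge2$ be the conductor exponent of $K_1/K_0$. The *symbol* of $h$ at $\eta\in L$ means the norm residue symbol of $d(h)(\eta)$ for $K_1L/L$.

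Suppose $\delta=2$ and $v(x)\in\mathbb Z$. Scale $x$ so that $v(x)=0$. Choose a uniformizer of $K_1$ whose trace and norm are equal, and take their common value as $\pi$. Define
$$\partial(1+\pi f)=\bar f\in xk[x]/\wp.$$
As in (5), the symbol of $h$ at an unramified point $\xi$ is $(-1)^{\mathrm{Tr}\,(\partial d(h))(\xi)}$. By (F5), these symbols determine $\partial d(h)$. In particular, $\partial d$ is a homomorphism on $H_{\mathfrak b}$.

**Lemma 10.** *If $\delta=2$ and $v(x)\in\mathbb Z$, then $\partial d:H_{\mathfrak b}\to xk[x]/\wp$ is onto. Otherwise, the symbols at points of the open disc map $H_{\mathfrak b}$ onto an infinite group.*

*Proof.* Let $n$ be odd and let $m$ be an integer with $m+nv(x)>0$. We claim that there is $h$ with
$$d(h)=1+cx^n+c'x^{2n},\qquad v(c)=m,\quad v(c')\ge2m,\tag{7}$$
and with any prescribed nonzero residue of $c/\pi^m$.

When $D=E$, choose self-adjoint generators of the two fixed arrows. They give a form $\begin{pmatrix}u&1\\1&\beta\end{pmatrix}$ with $u\beta=t^n$, where the middle arrow of $\beta$ is the second fixed arrow. Rescaling the generators multiplies $u\beta$ by any $c_1c_2$ with $c_i\in E^{\tau_i}$. The discriminant is $\mathrm{Nrd}(1-u\beta)$. It equals $1-c_1c_2t^n$ if $\sigma=1$, and $1-\mathrm N_{E/K}(c_1c_2)t^{2n}$ otherwise.

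In the unitary case this gives every $c$. For when $E/K_0$ is biquadratic, the two quadratic norm groups are distinct, and so generate $K_0^\times$.

In the critical case, first pass to the unramified quadratic extension of $K$. There $D=E$, and $E/K$ is trivial or totally ramified. Since one $\tau_i$ is trivial, every leading term occurs. Transfer back to $K$ gives (7).

If $\delta=2$ and $v(x)=0$, taking $m=1$ proves surjectivity.

Otherwise there are arbitrarily large odd $n$, and integers $m$, with $0<m+nv(x)<\delta-1$. The points $\eta=\xi\pi^{(\delta-1-m)/n}$ lie in the open disc, over tame extensions of $K_0$. There $d(h)(\eta)-1$ has valuation $\delta-1$. This is the last level on which the norm residue character is nontrivial. The symbol is therefore $(-1)^{\mathrm{Tr}(c_0\xi^n)}$ with $c_0\ne0$. By (F5), it is $-1$ for some $\xi$.

Again $d(h)\to1$ at each fixed point of the open disc as $n\to\infty$. The triangular argument of Lemma 9 finishes the proof. ∎

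## 7. Elements of order four

We use the following observation. Let $E/\mathbb Q_2$ be abelian with $\sqrt{-1}\in E$. Let $\tau$ be an automorphism of order two that lies in the inertia group and moves $\sqrt{-1}$. By Kronecker–Weber, after an unramified extension $E$ becomes $\mathbb Q_q(\zeta)$, with $\zeta$ of 2-power order. There $v_E(\tau\zeta-\zeta)=2$. So $E/E^\tau$ has different exponent two.

In particular, critical blocks have $\delta=2$. Also, every $\tau$-fixed element of $\mathfrak m_E^j$ is a trace from $\mathfrak m_E^j$ when $j$ is odd.

**Lemma 11.** *For an integral critical block, $2h\mapsto\partial d(h)$ is an isomorphism $2H_{\mathfrak b}\cong xk[x]/\wp$.*

*Proof.* The map is well defined by Lemma 8 and onto by Lemma 10.

Tensor the block over $K$ with $K(\sqrt{-1})$, equipped with conjugation. This gives a ramified unitary block. Let $T^\sharp$ be its basic ring, $E$ its vertex field, and $H^\sharp$ the group $L_0$ of its completion. Extension followed by transfer, using half the trace, is multiplication by two on $H_{\mathfrak b}$. So it suffices to show that $\partial d$ is injective on $H^\sharp$.

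*An order in which hermitian forms are even.* Choose generators of the arrows that are permuted by the involution, and let $t$ be their product around the polygon. Up to $K^\times$, we have $x=t$ if $\sigma=1$, and $x=t^2$ otherwise. Since $v(x)\in\mathbb Z$, the number $v_E(t)$ is an integer. It is even if both $\tau_i$ are ramified.

So we can choose integers $j_1+j_2=-v_E(t)$, with $j_i$ odd whenever $\tau_i$ is ramified. Let $T'$ be the order with $\mathcal O_E$ at each vertex, the lattice $\mathfrak m_E^{j_i}$ on the $i$-th fixed arrow, and $\mathcal O_E$ on the other arrows. It is admissible, and $\widehat T'[1/2]$ is the completion of $T^\sharp$. Every self-adjoint element of $T'_1$ has the form $c+\bar c$.

*The map $L_0(\widehat T')\to H^\sharp$ is onto.* Given a pencil, topological nilpotence provides a $\nu$-stable $T'_0$-lattice $\mathcal L\subset M$. Choose one that is maximal subject to $\mathcal L\subset\mathcal L^\vee$. The dual lattice $\mathcal L^\vee$ is also $\nu$-stable, and $\nu$ is nilpotent on $\mathcal L^\vee/\mathcal L$.

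If this quotient were nonzero, it would contain a nonzero element killed by $\nu$ and supported at one vertex. A lift at that vertex is isotropic, since no vertex is self-dual. Adjoining it would enlarge $\mathcal L$. So $\mathcal L=\mathcal L^\vee$. The pencil is thus a nonsingular hermitian form over $\widehat T'$, and it is even by the choice of $T'$.

*Counting.* Modulo the radical of $T'_0$, the ring $T'$ is one block with centre $k[x']$, where $x'$ and $x$ have the same weight. By Proposition 3, in each weight $L_0(\widehat T')$ has dimension at most that of $xk[x]/\wp$, which is finite.

The generators in the proof of that proposition lift to forms with discriminant $\mathrm{Nrd}(1-ct^j)$. The nonconstant terms of this polynomial have the weight of $t^j$. So the composite
$$L_0(\widehat T')\to H^\sharp\xrightarrow{\ \partial d\ }xk[x]/\wp$$
preserves weights. Both maps are onto, so both are bijective. ∎

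**Lemma 12.** *Let $\gamma$ be exceptional. Under Lemma 11, the component of $A(\gamma,n)$ in each integral critical block has weight $n$.*

*Proof.* Write the component as $f=\sum_{j\text{ odd}}f_jx^j$. Suppose $\xi_1,\dots,\xi_r\in\mathbb F_q^\times$ satisfy $\sum\xi_i^n=0$. Then $\sum(\xi_i)_*A(\gamma,n)=0$, by Proposition 3 for $T\otimes\mathbb F_q$.

Hence $\sum_if(\xi_i^{2\ell}x)=0$. So $\sum\xi_i^{\ell'j}=0$ whenever $f_j\ne0$. If $\ell'j\ne n$, this is impossible for large $q$: by (F5), the vectors $(\xi^n,\xi^{\ell'j})$ span $\mathbb F_q^2$ over $\mathbb F_2$. ∎

**Proposition 13.** *The group $2U_3$ is zero under the conditions of Theorem B(1), and is infinite otherwise.*

*Proof.* We have $2U_3=2H/(J\cap2H)$. If some critical string is not integral, this group is infinite by Lemmas 8 and 10.

Otherwise, Lemmas 7 and 11 show that the part of $2H$ of weight $n$ has dimension
$$d_n=\#\{I\text{-orbits of critical strings with }\ell'\mid n\}.$$
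Here we use that a block contains $[k:\mathbb F_2]$ inertia orbits of strings. By (6) and Lemma 12, $J\cap2H$ is a graded subspace. Its part of weight $n$ has dimension
$$c_n=\#\{\text{exceptional }\gamma:\deg\gamma\equiv n\pmod{N'}\}\le d_n.$$
Both numbers depend only on $n$ modulo $N'$. So the quotient is zero or infinite. It is zero exactly when the sums of $c_n$ and $d_n$ over the residues modulo $N'$ agree. This is the equality in Theorem B(1). ∎

## 8. The case without positive ends

**Lemma 14.** *If there is a ramified cycle but no positive end, then $U_3$ is infinite.*

*Proof.* The group $H$ is infinite by Lemma 10, so we may assume $J\ne0$. Then some $\gamma$ has a test. Since $2H=0$, statement (6) shows that $\gamma$ is not exceptional. So it has a test $\rho$ of type I or II. We use the notation $P,g,a,b$ of §3.

For a character $\Phi$ of $\Gamma_+$ or $P_+$, put $\Phi^*(h)=\Phi(ah^{-1}a^{-1})$. This is the duality defined by the involution of $T[s^{-1}]$, and $\Phi^*(g)=\Phi(g)$. If $\chi$ is a linear character of $P_+$ of finite order, then $(\mathrm{Ind}_{P_+}^{\Gamma_+}\chi)(g)$ is a 2-adic unit, by the fixed-point count in Lemma 5.

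*Type I is impossible.* Such a test gives an orthogonal induced module whose character is a unit at $g$. Constituents that are not self-dual occur in pairs, and symplectic constituents have even multiplicity. So there is an orthogonal simple constituent. Its block is a string with positive ends.

So $\rho$ has type II. Regard it as a character with values in the $2^m$-th roots of unity, where $m\ge3$ and $\rho^{2^{m-1}}=\phi$. Composing with the transfer, we may assume that $\rho$ is defined on all of $C^*(\gamma)$. Put $\chi=\rho|_{F_P}$. Its image is $\langle\zeta\rangle$, where $\zeta=\chi(b^2)$.

*The character $w$ is nontrivial on $F_P$.* Suppose not. Then the sign of the upper left matrix entry is a $P$-invariant character $F_P\to\{\pm1\}$ that sends $-1$ to $-1$. Multiplying by $\chi^{2^{m-2}}$ if necessary, we obtain such a character $\chi_0$ with $\chi_0(a^2)=1$. Extend it to $P_+$ by $\chi_0(ab)=1$.

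If $\chi_0(b^2)=1$, the induced module is orthogonal, and the preceding argument gives a positive end.

Otherwise $\chi_0^*=\mu^{\deg}\chi_0$, for a root of unity $\mu$ of 2-power order with $\mu^{\deg ab}=-1$. The operation $\Phi\mapsto\mu^{-\deg}\Phi^*$ has 2-power order, fixes $\mathrm{Ind}\,\chi_0$, and preserves values at $g^2$. It therefore fixes an irreducible constituent $\Phi$ with $\Phi(g^2)$ a unit. Then $\Phi(ab)$ is also a unit.

The block of $\Phi$ is a string. Both its ends are negative, so $\bar x=x$ and $\Phi^*=\Phi$. This gives $\Phi(ab)=-\Phi(ab)$, a contradiction.

Since $w(b^2)=1$, it follows that $\chi$ and $w\chi$ are not Galois conjugate. Let $\varepsilon,\varepsilon'\in\mathbb Q_2F_P$ be the idempotents of their Galois orbits. Let $L=\mathbb Q_q(\zeta)$, with $q$ large and with the involution $\tau:\zeta\mapsto\zeta^{-1}$. For characters $\Phi$ of $L$-representations of $G_+$, put
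$$B(\Phi)=\Phi(\gamma(\varepsilon-\varepsilon')).$$
This is integral, being a difference of sums of roots of unity.

*Some hermitian representation $W$ has $B(W)$ a unit.* On the centralizer of $\gamma$ in $G_+$, consider the function that equals $\rho$ on elements with odd-order part $\gamma$ and is zero elsewhere. Let $\Psi$ be its induction to $G_+$. Then $\Psi(\gamma f)=\chi(f)$ for $f\in F_P$, so $B(\Psi)=1$.

The indicator function of the 2-elements of a finite group is a $\mathbb Z_{(2)}$-combination of permutation characters [Dr]. Decomposing these into $\gamma$-eigenspaces shows that $\Psi$ is a $\mathbb Z_q$-combination of irreducible $L$-characters.

The involution $\Phi\mapsto\tau\Phi^*$ fixes $\Psi$ and preserves $B$ modulo the maximal ideal. So it fixes an irreducible $L$-character on which $B$ is a unit. The corresponding simple module $W$ carries an invariant hermitian form.

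*Conclusion.* Let $\omega$ be the automorphism of $T$ that multiplies each group element by its value under $w$. It is the identity modulo two, so $1-\omega$ kills $J$.

For each allowed $n$, let $h_n\in H$ be the image of the $\varepsilon$-component of $A_P$. On $W$, the form $\xi_*h_n$ has discriminant
$$\det\big(1-\xi^{2\deg ab}(1+a^{-2})\,ab\,(1+b^{-2})\ \big|\ \varepsilon W\big).$$
On $\varepsilon W$, the elements $a^2$ and $b^2$ commute with $ab$, and their eigenvalues generate $\langle\zeta\rangle$. By (5), the norm residue symbol is given by the absolute trace of the residue of $\xi^{2\deg ab}\,\mathrm{tr}_W(ab\,\varepsilon)$. The same formula holds for $\omega h_n$, with $\varepsilon'$ in place of $\varepsilon$.

Since $B(W)$ is a unit, so is $\mathrm{tr}_W(ab(\varepsilon-\varepsilon'))$. Thus $(1-\omega)h_n$ gives a function $\xi\mapsto\mathrm{Tr}(c\,\xi^n)$ with $c\ne0$. By (F5), the elements $(1-\omega)h_n$ are linearly independent. Hence the $h_n$ are independent modulo $J$. ∎

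## 9. Completion of the proofs

*Proof of Theorem B.* If there is no positive end and no ramified cycle, then $H=0$ by Lemma 7.

In general $U_3$ is countable and is killed by four. So it has the form $(\mathbb Z/2)^\alpha\oplus(\mathbb Z/4)^\beta$. Here $\beta=\dim2U_3$ is given by Proposition 13.

If there is a positive end, then $\alpha$ is infinite by Lemma 9. If there is a ramified cycle but no positive end, then $2U_3=0$ by Lemma 7, and $\alpha$ is infinite by Lemma 14. ∎

*Proof of Corollary C.* (1) If the class $\gamma=1$ is free, then $U_0$ is infinite. Otherwise $H\ne0$ by Lemma 5, so $U_3$ is infinite by Lemma 7 and Theorem B. Apply the same argument to $w\phi$.

(2) Here $\Gamma=\{\pm1\}\times V$, and projection to $\pm1$ gives a test of type I for every real class. So no class is free or exceptional. The trivial character is a critical string.

(3) Take $V=F\times D_\infty$ and $w=\phi$. Reflections of order two in $V$ have square $-1$ in $\Gamma$, so the class $1$ is free. If $F$ is a 2-group, every class is free for the same reason. Both $\iota_i$ are complex conjugation, and $\epsilon_i$ is minus the Frobenius–Schur indicator. For a 2-group, every real character has values in some $\mathbb Q_2(\zeta+\zeta^{-1})$, so every string with positive ends is critical.

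(4) By [LR], the assembly map is injective, with cokernel $\bigoplus U_*(V,1)$. The sum runs over the conjugacy classes of maximal virtually cyclic subgroups that map onto $D_\infty$. Such a subgroup exists exactly when some element of infinite order is conjugate to its inverse. Now apply (1). ∎

**Example.** Exceptional classes do occur. Let $V=SD_{16}*_{D_8}SD_{16}$ be the double along the dihedral subgroup of order eight, and take $w=\phi$. The only critical string is the two-dimensional character of $D_8$, and it is integral.

Take a faithful two-dimensional representation of $SD_{16}$ and multiply the images of the reflections by $\sqrt{-1}$. This gives a test with image $D_{16}$ for each of the $N'$ classes. No test is abelian on $S_\gamma\cap G_+$, because some reflection has square $-c$ with $c\in[D_8,D_8]$. So all classes are exceptional.

For the trivial orientation, the groups $U_0,U_1,U_2,U_3$ of this $V$ are therefore
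$$0,\qquad(\mathbb Z/2)^\infty,\qquad0,\qquad(\mathbb Z/2)^\infty\oplus(\mathbb Z/4)^\infty.$$
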